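\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[body={17cm,22cm}]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{exa}[equation]{Example}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cores}{Cores}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\sA}{\mathsf A}
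\newcommand{\sP}{\mathsf P}
\newcommand{\sV}{\mathsf V}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\BB}{\mathbb B}

\begin{document}

\title[Fibrations with two non-split fibres]{Strong Approximation for Fibrations over the Affine Line with Two Non-split Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over any number field, we prove an unconditional fibration theorem for strong approximation with Brauer--Manin obstruction in which two rational fibres may be non-split. We also treat pencils of torsors under a torus.
\end{abstract}

\tableofcontents

\section{Introduction}

The fibration method deduces approximation on a variety from approximation on the fibres of a morphism. Its main obstacle is the presence of non-split fibres. For rational points this obstacle has been overcome in many cases (see \cite{HBS}, \cite{HW}, \cite{BS}). For integral points, the fibration theorems of Colliot-Th\'el\`ene and Xu \cite{CTX} and of Colliot-Th\'el\`ene and Harari \cite{CTH} require every fibre to be split. Indeed, two non-split fibres over $e_1,e_2\in \mathbb A^1(k)$ already call for an \emph{integer} $t$ such that the prime factors of both $t-e_1$ and $t-e_2$ split in prescribed fields. This is a binary problem, of the same shape as the twin prime problem. In this paper we solve it over every number field and prove the corresponding fibration theorem.

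Throughout, $k$ is a number field, $\infty_k$ is its set of archimedean places, and $v_0\in\infty_k$ is fixed. We write $O_k$, $O_{k,S}$, $O_v$ and $\mathbf A_k$ for the integers, the $S$-integers, the local integers and the adeles. Varieties are separated. For a finite set $S$ of places, $\Pr_S$ is the map on adelic points which forgets the components in $S$. For $B\subseteq\Br(X)$, the set $X(\mathbf A_k)^B$ consists of the adelic points orthogonal to $B$.

\begin{definition}
i) A variety $X$ over $k$ satisfies strong approximation off $S$ if $X(k)$ is dense in $\Pr_S(X(\mathbf A_k))$. It satisfies strong approximation with Brauer--Manin obstruction off $S$ if $X(k)$ is dense in $\Pr_S(X(\mathbf A_k)^{\Br(X)})$.

ii) A scheme of finite type over a field is split if it has a geometrically integral open subscheme.
\end{definition}

\begin{definition}\label{adm}
Let $e_1\neq e_2$ in $k$, and let $X$ be a smooth geometrically integral variety over $k$. A morphism $f:X\to\mathbb A^1$ with geometrically integral generic fibre is admissible if

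i) the fibre over every closed point other than $e_1,e_2$ is split;

ii) the fibres over $e_1$ and $e_2$ each have a component of multiplicity one;

iii) $f$ is unbounded on every connected component of $X(k_{v_0})$.
\end{definition}

Nothing is assumed about the fields which split the two special fibres. Condition iii) is automatic when $v_0$ is complex. Derenthal and Wei \cite{DW} showed that some condition of this kind is necessary. Our main result is as follows.

\begin{thm}\label{main}
Let $f:X\to\mathbb A^1$ be admissible. Suppose that there are a dense open $U\subseteq\mathbb A^1$ and a finite subgroup $B\subset\Br(f^{-1}(U))$ such that $X_t(k)$ is dense in $\Pr_{v_0}(X_t(\mathbf A_k)^B)$ for all $t\in U(k)$ outside a thin set. Then $X$ satisfies strong approximation with Brauer--Manin obstruction off $v_0$.
\end{thm}

\begin{cor}\label{rc}
Let $X$ be smooth and geometrically integral. Let $f:X\to\mathbb A^1$ be proper, with rationally connected generic fibre, and assume i) and iii) of Definition \ref{adm}. If $X_t(k)$ is dense in $X_t(\mathbf A_k)^{\Br(X_t)}$ for all $t\in k$ outside a thin set, then $X$ satisfies strong approximation with Brauer--Manin obstruction off $v_0$.
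\end{cor}

By \cite{Bo}, the hypothesis on the fibres holds if they are birational to homogeneous spaces of connected linear groups with connected stabilizers. Torsors under tori have infinite Brauer groups modulo constants, and they need a separate argument.

\begin{thm}\label{tori}
Let $f:X\to\mathbb A^1$ be admissible, with $\bar k[X]^\times=\bar k^\times$. Suppose that a $k$-torus $T$ acts on $X$, that $f$ is $T$-invariant, and that $f$ is a $T$-torsor over $\mathbb A^1\setminus\{e_1,e_2\}$. Then $X$ satisfies strong approximation with Brauer--Manin obstruction off $\infty_k$.
\end{thm}

Derenthal and Wei ask in \cite[Question 1.3]{DW} for strong approximation on $P(\mathbf t)=N_{K/k}(z)$. They treat certain quartic extensions and, over $\mathbb Q$, products of linear polynomials in at least two variables. Their method for such products does not apply in one variable. Cao, Wei and Xu \cite{CWX} treat one variable when the fibres are split, and for cyclic $K/k$ under Schinzel's hypothesis. Theorem \ref{tori} applies to every $K/k$ when $P$ has exactly two roots, both in $k$ (Example \ref{norm}). Our method does not reach three non-split fibres, nor a non-split fibre over a point of degree greater than one.

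The analytic part of the paper belongs to the circle of ideas developed over $\mathbb Z$ by Matom\"aki and Radziwi\l\l\ \cite{MR}, Tao \cite{Ta}, Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pi}. The closest works are \cite{OA}, on shifted primes, and \cite{Wa}, on divisor correlations. We take from \cite{HR} and \cite{Pi} the use of long closed walks with centred weights. We take from \cite{OA} the marking of small prime divisors, together with the observation that averaging over the omitted marks makes the return of a large prime rare. No theorem of these papers is assumed. We use the Cauchy--Schwarz inequality to isolate one large prime between two others. This makes the comparison operators of \cite{OA} unnecessary, and it leaves an argument that works over any number field.

The paper is arranged in the following way.

In section 2, we construct a divisibility graph on $O_k$ and show that divisibility by a large prime can be replaced by its mean value (Proposition \ref{dec}).

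In section 3, we deduce a bilinear estimate (Proposition \ref{bil}) and solve the binary problem (Theorem \ref{twin}). This gives an integral form of \cite[Conjecture 9.1]{HW} for two rational points (Corollary \ref{hw}).

In section 4, we prove Theorem \ref{main} by fibration and Theorem \ref{tori} by descent.

In section 5, we apply Theorem \ref{tori} to norm equations.

\section{Structure of a divisibility graph}

No varieties occur in sections 2 and 3. There $X$ is a large real number, ``fixed'' means independent of $X$, and implied constants may depend on all fixed data.

Let $n_k=[k:\mathbb Q]$. Give $k_\infty=\prod_{v\in\infty_k}k_v$ its standard Euclidean structure, with unit ball $\BB$. Let $N$ denote the absolute norm of ideals and of elements of $k_\infty$. For $T\geq1$, let $\tau(T)\in k_\infty$ have component $T^{1/[k_{v_0}:\mathbb R]}$ at $v_0$ and $1$ elsewhere. We write $m\preccurlyeq T$ if $m/\tau(T)$ lies in a fixed bounded set.

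Let $\lambda\in k_\infty^\times$ and let $\fq$ be a non-zero ideal. By the unit theorem and the finiteness of the class number,
\begin{equation}\label{lat}
\lambda^{-1}\fq=\delta\Lambda_0,\qquad \delta=(N\fq/N\lambda)^{1/n_k},
\end{equation}
where $\Lambda_0$ lies in a fixed compact set of lattices. Hence any translate of $\lambda\BB$ contains $\gamma_0\delta^{-n_k}+O(1+\delta^{1-n_k})$ elements of any class modulo $\fq$, with $\gamma_0>0$ fixed. In particular, $O(T)$ elements $m\in O_k$ satisfy $m\preccurlyeq T$.

Fix a non-zero $c\in O_k$ and put
\begin{gather*}
\cL=\log X,\quad y=\cL^{1/2},\quad Y=\exp(\cL^{1/10}),\quad R=\lfloor\log\cL\rfloor,\\
r=1000,\quad J=\lfloor\cL^{1/10}\rfloor,\quad D=\binom{J+r}{r}\asymp\cL^{100}.
\end{gather*}

\begin{definition}\label{size}
A subset of $O_k$ has size $T$ if, for some fixed $x\in k_\infty^\times$, its elements $m$ satisfy $|m/x\tau(T)-1|\leq 1/4$. For $\xi\in k_\infty$ and $|m/x\tau(T)-1|\le 1/2$ we then write
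$$m^{i\xi}=\exp\big(i\langle\xi,\log(m/x\tau(T))\rangle\big).$$
\end{definition}

Let $\cS$ and $\cP$ be sets of pairwise non-associate prime elements of $O_k$, of sizes $y$ and $Y$, with $M=\#\cS\asymp y/\log y$. For large $X$, the sum of $1/N\pi$ over either set is at most $1$. Let $\mathcal A$ and $\cV$ be the sets of products of $r$ and of $J+r$ distinct elements of $\cS$, respectively.

\begin{definition}
A vertex is a pair $(n,s)\in O_k\times\cV$ with $s\mid n$. It is regular if at most $R$ elements of $\cS$ divide $n$ without dividing $s$. The set of regular vertices is denoted by $\cX$.

For $j\in O_k$, a $j$-step goes from a vertex $(n,s)$ to a vertex $(n',s')$ if
$$s=da,\qquad s'=db,\qquad n'=n+cjd$$
with $a,b\in\mathcal A$ coprime. Let $\sA_j$ be the matrix indexed by $\cX$ with entry $1/D$ for each $j$-step and $0$ elsewhere.
\end{definition}

All functions on $\cX$ are real, and norms are taken in $\ell^2(\cX)$. The transpose of $\sA_j$ is $\sA_{-j}$. For $\ell\in\cP$, let $\sP_\ell$ be multiplication by $1_{\ell\mid n}$. It commutes with $\sA_{\pm\ell}$.

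\begin{lem}\label{graph}
i) The row and column sums of $\sA_j$ are at most $\cL$. In particular $\|\sA_j\|\leq\cL$.

ii) Let $\ell\in\cP$ with $\ell\nmid j$. In any row of $\sA_j$, the entries for which $n'$ lies in a given class modulo $\ell$ have sum at most $\cL/D$.

iii) For $T\geq X$ and any fixed $A$, there are $O(T\,\#\cV\,\cL^{-A})$ non-regular vertices with $n/s\preccurlyeq T$.
\end{lem}

\begin{proof}
Given $(n,s)$, there are $D$ choices of $d$, and $d$ determines $n'$. If some $(n',db)$ is regular, at most $R+r$ elements of $\cS$ divide $n'$ and not $d$. So each $d$ gives at most $(R+r)^r\leq\cL$ entries. This proves i).

If $d=s/a$ and $d'=s/a'$ lead to the same class modulo $\ell$, then $\ell\mid a-a'$. Since $N(a-a')\leq\cL^{O(1)}<N\ell$, we get $a=a'$. This proves ii).

In iii), $n/s$ is divisible by $R$ distinct elements of $\cS$. For each $s$ this leaves $O(T/R!)$ possibilities, and $R!$ exceeds every fixed power of $\cL$.
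\end{proof}

The following proposition is the key step.

\begin{prop}\label{dec}
For each $\ell\in\cP$, let $\Phi_\ell:\cX\to[-1,1]$ be supported on vertices with $\ell\mid n$ and $n/s\preccurlyeq XY$. Put $h_\ell=\sum_{\ell'\neq\ell}\sA_{\ell'}\Phi_{\ell'}$. Then
$$\sum_{\ell}\|\sP_\ell\sA_{-\ell}h_\ell\|^2=\sum_\ell\frac{\|\sA_{-\ell}h_\ell\|^2}{N\ell}+O\Big(\cL^{-44}\sum_\ell\|\Phi_\ell\|^2+X\Big).$$
\end{prop}

\begin{proof}
Put $H=\exp(\cL^{1/8})$ and $\kappa=\lfloor\cL^{1/5}\rfloor$, and note that $\#\cV\leq H$. The difference of the two main sums is $\langle\cN\Phi,\Phi\rangle$. Here $\Phi=(\Phi_\ell)$, and $\cN$ is the symmetric matrix indexed by $\cX\times\cP$ with blocks
$$\cN_{\ell',\ell''}=\sum_{\ell\neq\ell',\ell''}\sP_{\ell'}\sA_{-\ell'}\cdot\sA_\ell\Big(\sP_\ell-\frac1{N\ell}\Big)\sA_{-\ell}\cdot\sA_{\ell''}\sP_{\ell''}.$$
Its absolute row sums are $O(Y^2\cL^4)\le H$, and it only links indices with $|n-n'|\leq H$.

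Let $\mathcal W$ be the set of elements of $O_k$ whose coordinates in a fixed integral basis lie in $[0,H^3]$. For $u\in O_k$, let $\cN_u$ be the restriction of $\cN$ to the indices with $n\in u+\mathcal W$. Only the windows with $u\in\mathcal U=O_k\cap H^4\tau(X)\BB$ meet the support of $\Phi$. Two linked indices lie in $(1+O(H^{-2}))\#\mathcal W$ common windows. Therefore
$$\langle\cN\Phi,\Phi\rangle=\frac1{\#\mathcal W}\sum_{u\in\mathcal U}\langle\cN_u\Phi,\Phi\rangle+O(\|\Phi\|^2).$$
We claim that
\begin{equation}\label{trace}
\frac1{\#\mathcal U}\sum_{u\in\mathcal U}\Tr(\cN_u^{2\kappa})\leq(\cL^{10}/D)^\kappa .
\end{equation}
Granting this, $\|\cN_u\|\leq\cL^6D^{-1/2}\ll\cL^{-44}$ for all $u$ outside a proportion $\cL^{-2\kappa}$ of $\mathcal U$. The exceptional windows contribute at most $XH^{O(1)}\cL^{-2\kappa}\ll X$, and the proposition follows.

\emph{Expansion of the trace.} The trace is a sum over closed walks in $\cX$ made of $4\kappa$ runs. The $i$-th run has a label $\ell_i\in\cP$ and consists of an $\ell_i$-step followed by a $(-\ell_i)$-step. Consecutive labels are distinct, and the midpoints of the odd runs lie in the window. If the $i$-th run starts at $(n_i,s_i)$, the walk has weight
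$$D^{-8\kappa}\prod_{i\text{ odd}}1_{\ell_i\mid n_i}\prod_{i\text{ even}}\Big(1_{\ell_i\mid n_i}-\frac1{N\ell_i}\Big).$$
Record a walk by its labels, its elements $s$ and its offsets $n-u$. There are $H^{O(\kappa)}=X^{o(1)}$ such records. Whether a record is a walk in $\cX$ depends only on $u$ modulo $W=\prod_{\pi\in\cS}\pi$. Its weight depends only on $u$ modulo the labels. The combined modulus has norm $X^{o(1)}$. By (\ref{lat}), we may therefore treat the residues of $u$ modulo $W$ and modulo the elements of $\cP$ as independent and uniform. The total error is $O(X^{-\eta})$ for a fixed $\eta>0$, which is negligible in (\ref{trace}). Now fix $u$ modulo $W$.

\emph{Cancellation.} If the label of an even run occurs in no other run, the expected weight is zero. For the remaining walks, bound each even factor by $1_{\ell_i\mid n_i}+1/N\ell_i$ and expand the product. Call a run \emph{active} if it carries the factor $1_{\ell_i\mid n_i}$. Fix the set of active runs, in at most $4^\kappa$ ways. Fix the partition of the runs according to their labels, in at most $(4\kappa)^{4\kappa}$ ways.

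The \emph{leader} of a class of this partition is its first active run, or its first run if none is active. All $2\kappa$ even runs lie in classes with at least two elements. Hence at least $\kappa$ runs are not leaders.

The expectation vanishes unless $n_i\equiv n_{i'}\pmod{\ell_i}$ whenever the runs $i,i'$ are active and in the same class. When these congruences hold, it equals
$$D^{-8\kappa}\prod_{i\text{ leader}}\frac1{N\ell_i}\prod_{i\text{ inactive, not a leader}}\frac1{N\ell_i}.$$
Each factor of the last product is at most $1/D$.

\emph{Counting.} Fix the labels and the initial vertex, and sum over the $8\kappa$ steps in order. By Lemma \ref{graph} i), each step with its weight $1/D$ contributes at most $\cL$. Suppose that the run $i$ is active and is not a leader. Its leader $i'$ satisfies $i'\leq i-2$. So the second step of the run $i-1$ must end in a class modulo $\ell_i$ which is already determined. Since $\ell_{i-1}\neq\ell_i$, this step contributes at most $\cL/D$ by Lemma \ref{graph} ii).

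Thus every run which is not a leader saves a factor $D$. The sum of $\prod_{i\text{ leader}}1/N\ell_i$ over the labels is at most $1$. There are $H^{O(1)}\leq2^\kappa$ initial vertices. The expected trace is therefore at most
$$8^\kappa(4\kappa)^{4\kappa}\cL^{8\kappa}D^{-\kappa}\leq(\cL^9/D)^\kappa,$$
which proves (\ref{trace}).
\end{proof}

\section{Approximation on the line with split primes}

We begin with a standard exponential sum. For a smooth function $F$ supported in $1+\frac12\BB$, put $\widetilde F(\xi)=\int F(z)e^{i\langle\xi,\log z\rangle}dz$. This function decays rapidly.

\begin{lem}\label{vdc}
Fix $F$ and $x$. There are $\gamma_1,\eta>0$, depending only on $k$, such that
$$\sum_{m\equiv m_0\ (\fq)}F\Big(\frac m{x\tau(T)}\Big)m^{i\xi}=\frac{\gamma_1N(x)T}{N\fq}\big(\widetilde F(\xi)+O(X^{-\eta})\big)$$
for $X^{1/10}\leq T\leq X$, $N\fq\leq X^{1/100}$ and $|\xi|\leq X^2$.
\end{lem}

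\begin{proof}
The points $z=m/x\tau(T)$ run through a translate of $\delta\Lambda_0$, as in (\ref{lat}). For $|\xi|\leq\delta^{-1/2}$, compare the sum with the integral.

Otherwise $\widetilde F(\xi)$ is negligible, and $|\xi|=\delta^{-\vartheta}$ with $1/2<\vartheta\ll1$. Put $\nu=\lfloor\vartheta\rfloor+2$. Along a line $z+j\delta\omega$ with $\omega\in\Lambda_0$, the $\nu$-th derivative of the phase at $z$ is $\pm(\nu-1)!\,\delta^\nu\langle\xi,(\omega/z)^\nu\rangle$. This is a non-zero form in $\omega$. By compactness and a partition of unity, we may assume that it has order of magnitude $|\xi|\delta^\nu$ on the support of $F$, for one bounded $\omega\in\Lambda_0$. Van der Corput's derivative tests \cite[Theorems 5.9 and 5.13]{Ti} then save a fixed power of $\delta$ on each line.
\end{proof}

\begin{definition}
Let $\alpha:O_k\to\mathbb R$ have support of size $T$. We call $\alpha$ uniform if, for every fixed $A$,
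$$\sum_{m\equiv m_0\ (\fq)}\alpha(m)m^{i\xi}\ll T\cL^{-A}$$
for all $m_0$, all $N\fq\leq\cL^A$ and all $|\xi|\leq X^2$.
\end{definition}

In the next two statements, $X^{1/10}\leq Q\leq X^{1/5}$, and $\alpha,\beta:O_k\to[-1,1]$ have supports of sizes $X/Q$ and $Q$. We assume that $\alpha$ is uniform and that $|\alpha|*|\beta|\leq1$, where $*$ is multiplicative convolution on $O_k$. Put $\varphi=\alpha*\beta$, extended by zero to $k$. The proof of the first statement is the method of \cite{MR}.

\begin{lem}\label{mr}
Fix $A$ and $C$. Let $w:k_\infty^2\to[-1,1]$ have Lipschitz constant at most $\cL^C$, and let $N\fq\leq\cL^C$. Then
$$\sum_{\substack{\ell\in\cP\\ \ell\equiv\ell_0\ (\fq)}}\ \sum_{m\equiv m_0\ (\fq)}\varphi(m)\,w\Big(\frac{\ell m}{\tau(Y)},\frac{\ell}{\tau(Y)}\Big)\ll XY\cL^{-A}.$$
\end{lem}

\begin{proof}
Divide $\cP$ into $\cL^{O(1)}$ parts on which the second argument of $w$ can be replaced by a constant, with total error $O(XY\cL^{-A})$. Divide the supports of $\alpha$ and $\beta$ into classes modulo $\fq$. It suffices to save an arbitrary power of $\cL$ for each of the resulting pieces. Let $P(\xi)=\sum\ell^{i\xi}$, $\hat\alpha(\xi)=\sum\alpha(m)m^{i\xi}$ and $\hat\beta(\xi)=\sum\beta(m)m^{i\xi}$ be the sums over one piece.

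Let $u\in k_\infty$ be the sum of the three logarithms in Definition \ref{size}. It is bounded. After a fixed cutoff, the weight becomes a compactly supported function $\omega(u)$ with
$$|\omega(u)-\omega(u')|\ll\cL^C|\tau(X)(u-u')|.$$
Convolve $\omega$ with a rescaled Schwartz function of compact spectrum. With a uniform error $O(\cL^{C-C'})$, we may then assume that its Fourier transform is supported in $\Xi=\cL^{C'}\tau(X)\BB$, where $C'$ is fixed and as large as we wish. Since $\|\omega\|_2\ll1$, it remains to prove, for every fixed $A'$, that
\begin{equation}\label{mean}
\int_\Xi|P\hat\alpha\hat\beta|^2\,d\xi\ll (XY)^2\cL^{n_kC'-2A'}.
\end{equation}

Consider frequencies $u_m$ indexed by elements $m\in O_k$ with $Nm\leq T$, where $e^{u_m}/m$ is independent of $m$. By (\ref{lat}), a translate of $\tau(X)^{-1}\BB$ contains $O(1+T/X)$ of them. The large sieve inequality gives
\begin{equation}\label{ls}
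\int_{2\Xi}\Big|\sum_m c_me^{i\langle\xi,u_m\rangle}\Big|^2d\xi\ll\cL^{n_kC'}(X+T)\sum_m|c_m|^2 .
\end{equation}
Applied to $\hat\alpha\hat\beta$, this bounds the part of (\ref{mean}) where $|P|\leq Y\cL^{-A'}$.

Let $\mathcal T$ be the rest of $\Xi$. Since $\nabla P\ll Y$, each point of $\mathcal T$ is the centre of a ball of radius $\gg\cL^{-A'}$ on which $|P|\geq Y\cL^{-A'}/2$. Apply (\ref{ls}) to $P^\nu$ with $\nu=\lceil\cL^{9/10}\rceil$. Here $Y^\nu\geq X$, and the coefficients are at most $\nu!$. We find that $\mathcal T$ meets at most $(\nu\cL)^{O(\nu)}=X^{o(1)}$ cubes of the unit grid. Choose any point $\xi_j$ in each of these cubes. By duality, and Lemma \ref{vdc} for a smooth majorant of the support of $\beta$,
$$\sum_j|\hat\beta(\xi_j)|^2\ll Q\cdot\max_j\sum_{j'}Q\big(|\widetilde F(\xi_j-\xi_{j'})|+X^{-\eta}\big)\ll Q^2.$$
Hence $\int_{\mathcal T}|\hat\beta|^2\ll Q^2$. Since $P\ll Y$ and $\hat\alpha\ll(X/Q)\cL^{-A'}$, we obtain (\ref{mean}).
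\end{proof}

\begin{prop}\label{bil}
Let $g:O_k\to[-1,1]$ be supported on $m\preccurlyeq X/Y$. Then
$$\Sigma=\sum_{\substack{a,b\in\mathcal A\\ \text{coprime}}}\ \sum_{\ell\in\cP}\ \sum_m g(m)\,\varphi\Big(\frac{a\ell m+c}{b}\Big)\ll M^rX\cL^{-11}.$$
\end{prop}

\begin{proof}
Put $\mu=X\#\cV$. On $\cX$ define $\Phi(n,s)=\varphi(n/s)$ and $G(n,s)=g(n/s)$, so that $\|\Phi\|^2\ll\mu$ and $\|G\|^2\ll\mu/Y$. Let $\sV_\ell$ be the isometry given by $(\sV_\ell\Phi)(n,s)=1_{\ell\mid n}\Phi(n/\ell,s)$. Then
$$\sV_\ell\sA_1=\sA_\ell\sV_\ell,\qquad \sV_\ell^*\sV_{\ell'}=\sV_{\ell'}\sV_\ell^*\quad(\ell\neq\ell').$$
Put $\Theta=\sA_1\Phi$. Each coprime pair $a,b$ arises from $\binom{M-2r}{J}$ elements $d$. A given vertex occurs in $\cL^{O(1)}$ non-zero terms, so Lemma \ref{graph} iii) gives
$$\Big\langle G,\sum_\ell\sV_\ell^*\Theta\Big\rangle=\frac1D\binom{M-2r}{J}\Sigma+O(\mu\cL^{-11}).$$
We have $D\,\#\cV=\binom Mr\binom{M-r}J$ and $J=o(M)$. So the coefficient of $\Sigma$ is $\asymp\#\cV/M^r$, and it suffices to show that $\|\sum_\ell\sV_\ell^*\Theta\|^2\ll Y\mu\cL^{-22}$.

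Expand this square. The diagonal is $O(\cL\|\Theta\|^2)=O(\cL^3\mu)$. Put $\Phi_\ell=\sV_\ell\Phi$ and let $h_\ell$ be as in Proposition \ref{dec}. The other terms add up to
$$\sum_{\ell\neq\ell'}\langle\sV_\ell\Theta,\sV_{\ell'}\Theta\rangle=\sum_\ell\langle\Phi_\ell,\sP_\ell\sA_{-\ell}h_\ell\rangle .$$
We have $\sum_\ell\|\Phi_\ell\|^2\ll Y\mu$. By Cauchy--Schwarz and Proposition \ref{dec}, it is enough to prove that $\sum_\ell\|\sA_{-\ell}h_\ell\|^2/N\ell\ll Y\mu\cL^{-44}$.

Put $h=\sum_\ell\sA_\ell\Phi_\ell$. Then $|h|\leq\cL^2$, $\|h\|^2\ll\cL^4Y\mu$ and $\|\sA_{-\ell}(h-h_\ell)\|^2\ll\cL^4\mu$. Fix a compactly supported Lipschitz function $\rho\geq0$ on $k_\infty$ which equals $1$ on $-\cP/\tau(Y)$. By positivity, we are reduced to
\begin{equation}\label{free}
\frac1Y\sum_{j\in O_k}\rho\Big(\frac j{\tau(Y)}\Big)\|\sA_jh\|^2\ll Y\mu\cL^{-44}.
\end{equation}

Expand $\|\sA_jh\|^2$ as a sum over pairs of $j$-steps from a vertex $(sm,s)$, with data $(a,b)$ and $(a',b')$. By Cauchy--Schwarz and the proof of Lemma \ref{graph} i), the terms with $a=a'$ contribute at most $\cL^2\|h\|^2/D\ll Y\mu\cL^{-94}$.

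In the terms with $a\neq a'$ we drop all regularity conditions, including those inside $h$. For given $j$, a vertex occurs in $\cL^{O(1)}$ non-zero terms, so the error is acceptable by Lemma \ref{graph} iii). The value $h(s'u,s')$ is thereby replaced by
$$h_{s'}(u)=\frac1D\sum_{a'',b''}\ \sum_{\ell\mid u}\varphi\Big(\frac{a''u/\ell+c}{b''}\Big)\ll\cL^{O(1)},$$
where $a'',b''\in\mathcal A$, $a''\mid s'$ and $b''$ is prime to $s'$. For each $s$ there are $\cL^{O(1)}$ choices of $a,b,a',b'$. It is therefore enough to show, for all $s',s''\in\cV$ and every fixed $A$, that
\begin{equation}\label{two}
\frac1Y\sum_{m,j}\rho\Big(\frac j{\tau(Y)}\Big)h_{s'}(u)h_{s''}(u')\ll XY\cL^{-A},\qquad u=\frac{am+cj}b,\quad u'=\frac{a'm+cj}{b'},
\end{equation}
where the sum is restricted to $u,u'\in O_k$. Since $a\neq a'$, we can solve for $m$ and $j$:
$$m=\frac{bu-b'u'}{a-a'},\qquad j=\frac{ab'u'-a'bu}{c(a-a')}.$$
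Their integrality is a condition on $u,u'$ modulo $q=c(a-a')$. All conjugates of $q$ and of the elements of $\mathcal A$ have absolute value between $\cL^{-O(1)}$ and $\cL^{O(1)}$.

Fix the classes of $u$ and $u'$ modulo $q$, and sum over $u'$ first. For each $u$, at most $Y\cL^{O(1)}$ values of $u'$ contribute. This part of (\ref{two}) thus has the form $\sum_uh_{s'}(u)w_0(u/\tau(Y))$. Here $w_0$ is defined on all of $k_\infty$, and its supremum and Lipschitz constant are $\cL^{O(1)}$. Finally, insert the definition of $h_{s'}$ and fix $a'',b''$. If $m'$ is the argument of $\varphi$, then
$$u=(b''\ell m'-c\ell)/a'',$$
and the remaining conditions are congruences on $\ell$ and $m'$ modulo $a''q$. Lemma \ref{mr} now gives (\ref{two}).
\end{proof}

Let $S$ be a finite set of places containing $\infty_k$ and the places above $2$. Let $E/k$ be a finite Galois extension, unramified outside $S$. Let $\fq_0$ be an ideal whose prime divisors are the finite places of $S$, such that the narrow ray class field modulo $\fq_0$ contains $E\cap k^{\rm ab}$.

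\begin{definition}
A prime element $\pi\in O_k$ is good if it is totally positive, $\pi\equiv1\pmod{\fq_0}$, and $(\pi)$ splits completely in $E$.
\end{definition}

Put $\Lambda(m)=\log Nm$ if $m$ is a good prime, and $\Lambda(m)=0$ otherwise. Let $Z=\exp(\cL^{1/20})$. For a constant $\gamma>0$, put
$$\Lambda^\sharp(m)=\gamma\prod_{N\fp\leq Z}(1-1/N\fp)^{-1}$$
if $m\equiv1\pmod{\fq_0}$ and $m$ has no prime ideal factor of norm at most $Z$. Put $\Lambda^\sharp(m)=0$ otherwise.

\begin{lem}\label{model}
One can choose $\gamma$ so that the following holds. Fix a totally positive $x\in k_\infty^\times$ and a smooth $F$ supported in $1+\frac14\BB$. For $X^{1/2}\leq T\leq X$, the function $F(m/x\tau(T))(\Lambda(m)-\Lambda^\sharp(m))$ is uniform.
\end{lem}

\begin{proof}
We may assume that $\fq_0\mid\fq$, that $m_0\equiv1\pmod{\fq_0}$ and that $m_0$ is prime to $\fq$. We show that the sums for $\Lambda$ and for $\Lambda^\sharp$ are both of the form
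\begin{equation}\label{mt}
\gamma'\,\frac{N(x)T}{\#(O_k/\fq)^\times}\,\widetilde F(\xi)+O(T\cL^{-A}),
\end{equation}
with constants $\gamma'>0$ independent of $x$, $F$, $\fq$ and $m_0$. We then choose $\gamma$ to make the two constants equal.

For $\Lambda^\sharp$ use Brun's pure sieve, that is, inclusion--exclusion truncated at $\nu=\lfloor\cL^{1/2}\rfloor$ prime ideals. The moduli have norm $X^{o(1)}$. The truncation error is $T\cL^{O(1)}O(\log\cL)^\nu/\nu!$. So (\ref{mt}) follows from Lemma \ref{vdc}.

For $\Lambda$, let $\mathcal C_\fq$ be the idele class group of $k$ modulo the finite unit ideles congruent to $1$ modulo $\fq$. With the measure induced from $k_\infty^\times$, its norm one subgroup has volume proportional to $\#(O_k/\fq)^\times$. Summing the weight $F(m/x\tau(T))m^{i\xi}$ over the permitted generators of an ideal gives a smooth function on one component of $\mathcal C_\fq$. Up to $O(T^{1/2}\cL^{O(1)})$, our sum is $1/[E:k]$ times the sum of this function over $N_{E/k}\mathfrak P$, with weight $\log N\mathfrak P$, where $\mathfrak P$ runs through the primes of $E$.

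Expand the function in Hecke characters $\psi$ modulo $\fq$. The coefficients decay rapidly as the archimedean parameter of $\psi$ moves away from $\xi$, so only parameters of size $V\leq X^3$ matter. By \cite{Co}, a Hecke $L$-function of $E$ modulo $\fq$ has no zero in
$$\Re s\geq1-\frac{c_E}{\log N\fq+(\log V)^{2/3}(\log\log V)^{1/3}},$$
apart from a possible real zero of a real character. Here $c_E>0$, and $V\geq 10$ bounds both $\Im s$ and the archimedean parameter. By \cite{Fo}, a real zero is at distance $\gg_\epsilon N\fq^{-\epsilon}$ from $1$. We may therefore move the contour for $L(s,\psi\circ N_{E/k})$ to $\Re s=1-\cL^{-3/4}$, with an error $O(T\exp(-\cL^{1/5}))$. The poles come from the characters of $\Gal(E/k)$. These equal $1$ on our component, by the choice of $\fq_0$. Their residues give (\ref{mt}).
\end{proof}

\begin{thm}\label{twin}
Let $c\in O_{k,S}^\times$, and let $\theta_1,\theta_2\in O_{k,S}$ be non-zero and coprime, with $\theta_1\theta_2>0$ at $v_0$ if $v_0$ is real. For $v\in S$, let $z_v\in k_v\setminus\{0,-c\}$. Assume that $z_v/\theta_1$ and $(z_v+c)/\theta_2$ are positive for real $v$ and lie in $1+\fq_0O_v$ for finite $v$. Then the equation
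$$\theta_2m_2=\theta_1m_1+c$$
has solutions with the following properties.

i) $m_1$ and $m_2$ are products of good primes of arbitrarily large norm, and $m_1m_2$ is squarefree.

ii) $\theta_1m_1$ is arbitrarily large at $v_0$, and arbitrarily close to $z_v$ for $v\in\infty_k\setminus\{v_0\}$.
\end{thm}

\begin{proof}
Define totally positive $x_1,x_2\in k_\infty^\times$ as follows. At $v\neq v_0$ their components are $z_v/\theta_1$ and $(z_v+c)/\theta_2$. At $v_0$ they are $1$ and $\theta_1/\theta_2$.

Fix a large $C$ and then a small $\epsilon>0$. Let $\cS$, $\cP$ and $\cP'$ be the sets of good primes in $\tau(T')(1+\epsilon\BB)$ for $T'=y$, $Y$ and $X^{1/10}$, respectively. Their elements are pairwise non-associate. By Hecke's equidistribution theorem in $E$, each set has $\asymp T'/\log T'$ elements. Fix a smooth $F\geq0$ which equals $1$ on $1+C\epsilon\BB$ and is supported in $1+2C\epsilon\BB$. With $T=X^{9/10}/Y$, put
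$$I(f_1,f_2)=\sum f_1(n_1)f_2(n_2)\,F\Big(\frac{n_1}{x_1\tau(T)}\Big)F\Big(\frac{n_2}{x_2\tau(T)}\Big).$$
The sum is over coprime $a,b\in\mathcal A$, over $\ell,\ell'\in\cP$ and $p,p'\in\cP'$, and over $n_1,n_2\in O_k$ with
$$\theta_2u_2n_2=\theta_1u_1n_1+c,\qquad u_1=a\ell p,\quad u_2=b\ell'p'.$$
A non-zero term of $I(\Lambda,\Lambda)$ gives a solution $m_i=u_in_i$ of the required kind. Note that $m_1$ and $m_2$ are coprime because $c$ is an $S$-unit. So it suffices to show that $I(\Lambda,\Lambda)>0$ for large $X$.

Clear the denominators of the equation and apply Proposition \ref{bil}. Take $\beta$ to be the indicator function of $\theta_2\cP\cP'$, and
$$\alpha(n)=\cL^{-3}F\Big(\frac n{x_2\tau(T)}\Big)(\Lambda-\Lambda^\sharp)(n),\qquad g(m)=\cL^{-2}\sum_{\theta_1pn=m}F\Big(\frac n{x_1\tau(T)}\Big)\Lambda(n).$$
The function $\alpha$ is uniform by Lemma \ref{model}. We obtain $I(\Lambda,\Lambda-\Lambda^\sharp)\ll M^rX\cL^{-6}$. Exchanging the two sides of the equation gives the same bound for $I(\Lambda-\Lambda^\sharp,\Lambda^\sharp)$. Hence
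\begin{equation}\label{comp}
I(\Lambda,\Lambda)=I(\Lambda^\sharp,\Lambda^\sharp)+O(M^rX\cL^{-6}).
\end{equation}

To bound $I(\Lambda^\sharp,\Lambda^\sharp)$ from below, fix coprime $u_1,u_2$ and impose three conditions on $n_1$:
\begin{itemize}
\item $n_1\in x_1\tau(T)(1+\epsilon\BB)$;
\item $n_1\equiv z_v/\theta_1u_1$ modulo a fixed high power of $\fq_0$, at each finite $v\in S$;
\item $\theta_1u_1n_1+c\in\theta_2u_2O_{k,S}$.
\end{itemize}
Then $n_2\in O_k$, both $n_i$ are congruent to $1$ modulo $\fq_0$, and both values of $F$ equal $1$. The congruences define one class modulo an ideal of norm $\asymp Nu_2=X^{1/10+o(1)}$. For $\fp\notin S$, the condition $\fp\nmid n_1n_2$ removes a proportion at most $2/N\fp<1$ of this class, independently for different $\fp$. By (\ref{lat}) and Brun's pure sieve, $\gg T/(Nu_2\log^2Z)$ values of $n_1$ survive all $\fp$ of norm at most $Z$.

There are $\gg M^{2r}Y^2X^{1/5}\cL^{-4}$ pairs $u_1,u_2$, and $Nu_2\asymp y^rYX^{1/10}$. Therefore
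$$I(\Lambda^\sharp,\Lambda^\sharp)\gg M^{2r}y^{-r}X\cL^{-4}\gg M^rX\cL^{-5}.$$
Together with (\ref{comp}), this proves the theorem.
\end{proof}

\begin{cor}\label{hw}
Let $K_1,K_2$ be finite extensions of $k$, unramified outside $S$. Let $e_1,e_2\in O_{k,S}$ with $e_1-e_2\in O_{k,S}^\times$. For $v\in S$ let $t_v\in k_v\setminus\{e_1,e_2\}$, with $(t_{v_0}-e_1)(t_{v_0}-e_2)>0$ if $v_0$ is real. Assume, for $i=1,2$, that
$$\sum_{v\in S}\inv_v(\chi,t_v-e_i)=0\quad\text{for all }\chi\in\ker\big[H^1(k,\mathbb Q/\mathbb Z)\to H^1(K_i,\mathbb Q/\mathbb Z)\big].$$
Then there is $t\in O_{k,S}$ such that

i) $t$ is arbitrarily close to $t_v$ for $v\in S\setminus\{v_0\}$;

ii) $t$ is arbitrarily large at $v_0$, with the sign of $t_{v_0}-e_1$ if $v_0$ is real;

iii) if $v\notin S$ and $v(t-e_i)>0$, then $K_i$ has a place of degree one over $v$.
\end{cor}

\begin{proof}
Let $E$ be the Galois closure of $K_1K_2$, and take $\fq_0$ highly divisible. Consider the idele with components $t_v-e_i$ in $S$ and $1$ elsewhere. By the hypothesis and the norm limitation theorem, it equals $b_iN_{K_i/k}(y_i)$ for some $b_i\in k^\times$ and some idele $y_i$ of $K_i$.

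By Dirichlet's theorem for ray classes, there is $\zeta_i\in K_i^\times$ such that $\zeta_i/y_i$ is totally positive, is close to $1$ at the finite places over $S$, and has as divisor one prime of degree one outside $S$. We may take these two primes over different places of $k$. Apply Theorem \ref{twin} with
$$\theta_i=b_iN_{K_i/k}(\zeta_i),\qquad c=e_1-e_2,\qquad z_v=t_v-e_1.$$
Then $t=e_1+\theta_1m_1=e_2+\theta_2m_2$ has the required properties.
\end{proof}

\section{Proof of the main theorems}

From now on $X$ is again a variety. With Corollary \ref{hw} at hand, the first proof follows the method of Harari \cite{Ha}, in the form given in \cite[Theorem 9.17]{HW}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $(x_v)\in X(\mathbf A_k)^{\Br(X)}$, and fix an open neighbourhood of its projection away from $v_0$. Shrink $U$ so that $e_1,e_2\notin U$ and so that $X_U=f^{-1}(U)$ is smooth over $U$, with geometrically integral fibres.

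Let $P_1=t-e_1$, $P_2=t-e_2$, $P_3,\dots,P_n$ be the monic irreducible polynomials defining the points of $\mathbb A^1\setminus U$. Put $k_i=k[t]/(P_i)$ and let $e_i\in k_i$ be the class of $t$. Choose a component $Y_i$ of multiplicity one in the $i$-th fibre, geometrically integral over $k_i$ if $i\geq3$. The residues of $B$ along $Y_i$ define a finite abelian extension $F_i/k(Y_i)$, with group $G_i$. Let $L_i$ and $K_i$ be the algebraic closures of $k_i$ in $k(Y_i)$ and in $F_i$. Thus $L_i=k_i$ for $i\geq3$. Put
$$H_i=\ker[G_i\to\Gal(K_i/L_i)],\qquad C_i=\ker[H^1(k_i,\mathbb Q/\mathbb Z)\to H^1(K_i,\mathbb Q/\mathbb Z)].$$
Let $\Gamma\subset\Br(X_U)$ be the finite group generated by $B$ and the classes $\Cores_{k_i/k}(\chi,f-e_i)$ with $\chi\in C_i$.

Choose a finite set $S$ of places, containing $\infty_k$ and the places dividing $2\#\Gamma$, and a model $\mathbf X\to\mathbb A^1_{O_{k,S}}$. By spreading out and the Lang--Weil estimates, we may assume the following.

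1) The given neighbourhood has factor $\mathbf X(O_v)$ at every $v\notin S$.

2) The polynomial $\prod P_i$ has coefficients in $O_{k,S}$ and unit discriminant, and the $K_i$ are unramified outside $S$. Let $\mathbf U$ be the open subset of $\mathbb A^1_{O_{k,S}}$ where $\prod P_i$ is invertible.

3) The group $\Gamma$ extends to $\mathbf X_{\mathbf U}$, which is smooth over $\mathbf U$, and each closed fibre of $\mathbf X_{\mathbf U}\to\mathbf U$ has a rational point.

4) A dense open subset of $Y_i$ has a model $\mathbf Y_i\subset\mathbf X$ over $O_{L_i,S}$ along which $f$ is smooth and over which $F_i$ is \'etale. For every place $u$ of $L_i$ outside $S$, the fibre of $\mathbf Y_i$ at $u$ has a rational point. If $u$ splits completely in $K_i$, every element of $H_i$ is the Frobenius of such a point.

\emph{Step 1: the local data.} The set $X_U(k_{v_0})$ is dense in $X(k_{v_0})$ and has finitely many connected components. So the component of $x_{v_0}$ in $X(k_{v_0})$ contains a component $\mathcal C$ of $X_U(k_{v_0})$ on which $f$ is unbounded. Move $x_{v_0}$ into $\mathcal C$. This does not affect the Brauer--Manin pairing. If $v_0$ is real, $f(\mathcal C)$ is an unbounded interval which avoids $e_1$ and $e_2$.

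By Harari's formal lemma, $X_U(\mathbf A_k)^\Gamma$ is dense in $X(\mathbf A_k)^{\Gamma\cap\Br(X)}$ (see \cite[2.1.1 and 2.6.1]{Ha} and \cite[\S2]{CTX}). After enlarging $S$, we may therefore assume that $x_v\in X_U(k_v)$ for $v\in S$ and that
\begin{equation}\label{orth}
\sum_{v\in S}\inv_v\gamma(x_v)=0\quad\text{for all }\gamma\in\Gamma.
\end{equation}
Put $t_v=f(x_v)$ for $v\in S$.

Choose distinct places $v_1,\dots,v_n\notin S$ such that $v_i$ splits completely in $K_i$. Choose $t_{v_i}\in O_{v_i}$ with $v_i(P_i(t_{v_i}))=1$. For infinitely many places, the reduction of a thin set misses a fixed positive proportion of the residue classes \cite[\S3.6]{Se}. So there are a further place $v_{n+1}$ and $t_{v_{n+1}}\in\mathbf U(O_{v_{n+1}})$ whose residue class contains no element of the thin set in the statement.

The classes $\Cores_{k_i/k}(\chi,t_v-e_i)$ vanish for $v=v_1,\dots,v_{n+1}$. By (\ref{orth}), Corollary \ref{hw} applies to $S\cup\{v_1,\dots,v_{n+1}\}$. It gives $t\in U(k)\cap O_{k,S}$ outside the thin set.

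\emph{Step 2: an adelic point of $X_t$.} For $v\in S\setminus\{v_0\}$, choose $x_v'\in X_t(k_v)$ close to $x_v$. Choose $x'_{v_0}\in\mathcal C$ over $t$. Then (\ref{orth}) holds for the $x'_v$. If $v\notin S$ and $t\in\mathbf U(O_v)$, choose $x'_v\in\mathbf X(O_v)$ over $t$, using 3) and Hensel's lemma. All of $\Gamma$ vanishes at this point.

The remaining places form disjoint finite sets
$$\Sigma_i=\{v\notin S:\ n_v=v(P_i(t))>0\}.$$
Each $v\in\Sigma_i$ determines a place of $k_i$ of degree one over $v$. For $i\geq3$, call it $u$. For $i\leq2$, let $u$ be the place of $L_i$ below a place of $K_i$ of degree one over $v$. In this case $u$ splits completely in $K_i$, because $K_i/L_i$ is Galois.

By 4), choose a rational point $y_v$ of $\mathbf Y_i$ over $u$, and lift it to $x'_v\in\mathbf X(O_v)$ over $t$. By \cite[Corollaire 2.4.3]{Ha}, with the appropriate sign convention for residues,
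$$\inv_v\beta(x'_v)=n_v\,(\partial_{Y_i}\beta)(\Frob_{y_v})\quad\text{for }\beta\in B.$$
Put $\sigma_i=\sum_{v\in\Sigma_i}n_v\Frob_{y_v}\in G_i$. We claim that $\sigma_i\in H_i$. For $i\leq2$, every term lies in $H_i$. For $i\geq3$ and $\chi\in C_i$, we have
$$\chi(\sigma_i)=\sum_{v\notin S}\inv_v\Cores_{k_i/k}(\chi,t-e_i)=0$$
by global reciprocity and (\ref{orth}). This proves the claim.

Since $v_i\in\Sigma_i$ and $n_{v_i}=1$, condition 4) allows us to change $y_{v_i}$ so that $\sigma_i=0$. Then $(x'_v)$ lies in $X_t(\mathbf A_k)^B$, and its projection lies in the given neighbourhood. By hypothesis, this neighbourhood contains a point of $X_t(k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rc}]
The morphism $f$ has a section over $\bar k$ by \cite{GHS}, so it is admissible. The Brauer group of the generic fibre is finite modulo $\Br(k(t))$. Choose $U$ and a finite subgroup $B\subset\Br(f^{-1}(U))$ which maps onto this quotient. By \cite[Proposition 4.1]{HW}, the group $B$ maps onto $\Br(X_t)/\Br(k)$ for $t$ outside a thin set. Now apply Theorem \ref{main}.
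\end{proof}

Theorem \ref{tori} is proved by descent, as in \cite{HBS} and \cite{DW}. To obtain a morphism to $X$, we remove the locus where two coordinates vanish, as Cao and Xu do for toric varieties in \cite[\S2]{CX}.

Let $K_{ij}$ be finitely many finite extensions of $k$, where $i=1,2$ and $j\ge1$. On $\mathbb W=\prod_{i,j}\Res_{K_{ij}/k}(\mathbb A^1)$ consider the functions
$$F_i=\lambda_i\prod_jN_{K_{ij}/k}(x_{ij})^{r_{ij}},\qquad\lambda_i\in k^\times,\quad r_{ij}\geq1,\quad r_{i1}=1.$$
Over $\bar k$, the space $\mathbb W$ has coordinates indexed by the embeddings of the $K_{ij}$. For $c\in k^\times$, let $V\subset\mathbb W$ be the smooth hypersurface $F_2=F_1+c$. Let $V^\circ\subset V$ be the open subset where at most one coordinate vanishes.

\begin{prop}\label{tors}
If $F_1$ is unbounded on $V(k_{v_0})$, then $V^\circ$ satisfies strong approximation off $\infty_k$.
\end{prop}

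\begin{proof}
Let $S$ be a large finite set of places, and let $p_v\in V^\circ(k_v)$ for $v\in S$. We look for a rational point which is close to $p_v$ for finite $v\in S$ and is integral on $V^\circ$ outside $S$. We may assume that no coordinate of any $p_v$ vanishes, and that $F_1F_2(p_{v_0})>0$ if $v_0$ is real.

Choose an ideal $\fm$ supported in $S$ such that multiplying $x_{11}$ and $x_{21}$ by elements congruent to $1$ modulo $\fm$ does not spoil the approximation. Put $d=[K_{11}:k][K_{21}:k]$. By Chevalley's theorem \cite{Ch}, there is an ideal $\mathfrak n$ prime to $S$ such that every unit of $k$ congruent to $1$ modulo $\fm\mathfrak n$ is the $d$-th power of a unit congruent to $1$ modulo $\fm$. Add the prime divisors of $\mathfrak n$ to $S$. At these places take points $p_v$ with unit coordinates, and require only that the coordinates remain units.

Let $E$ be the Galois closure over $k$ of the ray class fields of $K_{11}$ and $K_{21}$ modulo $\fm\mathfrak n$. Take $\fq_0$ divisible by $\fm\mathfrak n$. If $m$ is a product of good primes, then $m=\varepsilon N_{K_{i1}/k}(\zeta)$, with $\zeta\equiv1\pmod{\fm\mathfrak n}$ integral and $\varepsilon$ a unit. Since $\varepsilon\equiv1\pmod{\fm\mathfrak n}$, the element $m$ is itself the norm of an integer of $K_{i1}$ congruent to $1$ modulo $\fm$.

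By Dirichlet's theorem, choose $p=(x_{ij})\in\mathbb W(k)$ close to $p_v$ for finite $v\in S$, with the same signs as $p_v$ at the real places, such that each $x_{ij}$ generates outside $S$ a prime of degree one. Take these primes over distinct places of $k$. Apply Theorem \ref{twin} with $\theta_i=F_i(p)$ and $z_v=F_1(p_v)$. Write $m_i=N_{K_{i1}/k}(\zeta_i)$ as above, and replace $x_{i1}$ by $\zeta_ix_{i1}$.

The new point lies on $V$ and is close to $p_v$ for finite $v\in S$. Outside $S$ its coordinates are integral, and the product of their norms is squarefree. Hence at most one coordinate vanishes in each reduction, and the point is integral on $V^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tori}]
Put $U=\mathbb A^1\setminus\{e_1,e_2\}$. Over $\bar k$ we have $X_U\cong U\times T$. So $\Pic(X_{U,\bar k})=0$, and there are exact sequences of Galois modules
\begin{gather*}
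0\to\mathbb Z^2\to\bar k[X_U]^\times/\bar k^\times\to T^*\to0,\\
0\to\bar k[X_U]^\times/\bar k^\times\to\Div_{X_{\bar k}\setminus X_{U,\bar k}}(X_{\bar k})\to\Pic(X_{\bar k})\to0.
\end{gather*}
Here $T^*$ is the character group of $T$, and $\mathbb Z^2$ is generated by $f-e_1$ and $f-e_2$.

Let $T'$ be the torus with character group $\bar k[X_U]^\times/\bar k^\times$. Then $T=\ker(T'\to\mathbb G_m^2)$. Let $K_{ij}$ and $r_{ij}$ be the fields of constants and the multiplicities of the components of $f^{-1}(e_i)$, numbered so that $r_{i1}=1$. The second sequence gives a surjection
$$\rho:\ T_0=\prod_{i,j}\Res_{K_{ij}/k}(\mathbb G_m)\to T'.$$
Its composite with $T'\to\mathbb G_m^2$ is given by the two monomials $\prod_jN_{K_{ij}/k}(x_{ij})^{r_{ij}}$.

Let $(x_v)\in X(\mathbf A_k)^{\Br(X)}$. By descent theory \cite[Theorem 6.1.2]{Sk}, this point lifts to an adelic point of a universal torsor $\mathcal Y\to X$. By the local description of torsors \cite[Theorem 4.3.1]{Sk}, the restriction $\mathcal Y_U$ of $\mathcal Y$ to $X_U$ is the pull-back of $\rho$ along a morphism $\psi:X_U\to T'$. This morphism comes from an equivariant splitting of $\bar k[X_U]^\times\to\bar k[X_U]^\times/\bar k^\times$.

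The splitting sends the class of $f-e_i$ to $(f-e_i)/\lambda_i$, with $\lambda_i\in k^\times$. As one sees over $\bar k$, the map $\psi$ is a $T$-equivariant isomorphism from $X_U$ onto the preimage of the curve
$$\big\{\big((t-e_1)/\lambda_1,\ (t-e_2)/\lambda_2\big):t\in U\big\}\subset\mathbb G_m^2.$$
Thus $\mathcal Y_U=V\cap T_0$, where $V$ is defined with these $\lambda_i$ and with $c=e_1-e_2$. On this set, $f-e_i=F_i$.

We claim that the projection $g:V\cap T_0\to X$ extends to $V^\circ$. Work over $\bar k$. Let $Z$ be a component of $f^{-1}(e_1)$, with corresponding coordinate $x_Z$; the case of $e_2$ is the same. Let $\Delta\subset V^\circ$ be the divisor $x_Z=0$. It is reduced and irreducible, because $r_{21}=1$. It is a single orbit of the group $\rho^{-1}(T)$, which maps onto $T$.

Hence the restriction of $\ord_\Delta$ to $\bar k(X)$ is a $T$-invariant valuation, and so is $\ord_Z$. By the definition of $\rho$, the two agree on $\bar k[X_U]^\times$. Both are positive on $f-e_1$, so they also agree on $\bar k(f)$. They therefore agree on all $T$-eigenfunctions in $\bar k[X_U]$. An invariant valuation of a sum of eigenfunctions of distinct weights is the minimum of the valuations of the terms. So the two valuations are equal, and $g$ is defined at the generic point of $\Delta$. By equivariance it is defined on all of $\Delta$. This proves the claim.

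The image of $\mathcal Y(k_{v_0})$ in $X(k_{v_0})$ is non-empty, open and closed. So $f$ is unbounded on $\mathcal Y(k_{v_0})$, and hence $F_1$ is unbounded on $V(k_{v_0})$.

Since $\mathcal Y$ is smooth and $\mathcal Y_U$ is a geometrically integral dense open subset, $\mathcal Y_U(\mathbf A_k)$ is dense in $\mathcal Y(\mathbf A_k)$. Thus any open neighbourhood of $(x_v)$ has a non-empty open preimage in $V^\circ(\mathbf A_k)$. By Proposition \ref{tors}, the projection of this preimage away from $\infty_k$ contains a rational point. Its image under $g$ is the required point of $X(k)$.
\end{proof}

\section{An example}

Heath-Brown and Skorobogatov \cite{HBS} studied rational points on the following varieties over $\mathbb Q$, and Swarbrick Jones \cite{SJ} did so over number fields. They apply the circle method to a homogeneous equation, in which the denominator of $t$ is an extra variable. Theorem \ref{tori} gives the corresponding result for integral points.

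\begin{exa}\label{norm}
Let $K/k$ be a finite extension, and let $P(t)=a(t-e_1)^{r_1}(t-e_2)^{r_2}$ with $a\in k^\times$, $e_1\neq e_2$ in $k$ and $r_1,r_2\geq1$. Let $X$ be the smooth locus of
$$P(t)=N_{K/k}(z).$$
Suppose that there is $v_0\in\infty_k$ such that either

1) $K$ embeds over $k$ into $k_{v_0}$, or

2) $v_0$ is real and $P$ is negative between $e_1$ and $e_2$ in $k_{v_0}$.

\noindent Then $X$ satisfies strong approximation with Brauer--Manin obstruction off $\infty_k$.
\end{exa}

\begin{proof}
Away from $e_1$ and $e_2$, the map $f=t$ is a torsor under the norm one torus of $K/k$. Over $\bar k$ the equation becomes $P(t)=z_1\cdots z_n$. The fibre over $e_i$ has the components $Z_{ij}=\{t=e_i,\ z_j=0\}$, and
$$\operatorname{div}(t-e_i)=\sum_jZ_{ij},\qquad\operatorname{div}(z_j)=r_1Z_{1j}+r_2Z_{2j}.$$
So all components have multiplicity one. A unit on $X_{\bar k}$ is a constant times a monomial in $t-e_1$, $t-e_2$ and the $z_j$. By the formulas above, such a monomial has trivial divisor only if it is a power of the constant function $z_1\cdots z_n(t-e_1)^{-r_1}(t-e_2)^{-r_2}$. Hence $\bar k[X]^\times=\bar k^\times$.

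It remains to check Definition \ref{adm} iii). Every component of $X(k_{v_0})$ contains a point with $P(t)\neq0$. In case 1), one coordinate, say $z_1$, takes values in $k_{v_0}$. Keeping the other coordinates fixed and solving for $z_1$ gives a section of $f$ through that point. If 1) fails and 2) holds, the norm is non-negative at $v_0$, so $t$ lies outside the interval between $e_1$ and $e_2$. We can then move $t$ to infinity while rescaling $z$. In both cases $f$ is unbounded on the component, and Theorem \ref{tori} applies.
\end{proof}

\end{document}
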